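\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\KK}{\mathbf K}
\newcommand{\W}{\mathsf W}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\scan}{\operatorname{sc}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{ques}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
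\numberwithin{equation}{section}

\title[Homeomorphism groups without CW homotopy type]
{Homeomorphism groups of Euclidean spaces and spheres
 without the homotopy type of a CW complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a manifold $M$ let $\HH(M)$ be its group of homeomorphisms with the
compact-open topology. It is shown that, for every odd $n\ge5$, the groups
$\Top(n)=\HH(\IR^n)$ and $\HH(S^n)$ do not have the homotopy type of a CW
complex. Each of them contains a compact set which carries non-zero rational
homology classes of the group in infinitely many degrees. Hence there is a
sphere bundle over a compact metric space which is not induced from any CW
complex. Compact sets of the same kind occur in small open subsets of the
homeomorphism group of every $n$-manifold. Thus in these dimensions the group is
not an ANR, and the group of compactly supported homeomorphisms with the Whitney
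topology is not an $(l_2\times\IR^\infty)$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the homotopy type of homeomorphism groups, taken as
topological spaces and not replaced by their singular complexes. For a manifold
$M$, the group $\HH(M)$ of homeomorphisms carries the compact-open topology unless
the Whitney topology is specified. The subgroup of homeomorphisms with compact
support is denoted by $\HH_c(M)$.

If $M$ is compact, $\HH(M)$ is locally contractible (\cite{Cer}, \cite{EK}). It is
an $l_2$-manifold for surfaces (\cite{LM}, \cite{Geo}, \cite{T1}), and an ANR for
Hilbert cube manifolds \cite{Fe}. The Homeomorphism Group Problem \cite{West} asks
whether it is an ANR, equivalently an $l_2$-manifold, in every dimension. Banakh,
Mine, Sakai and Yagasaki proposed a non-compact version and proved it for surfaces.

\begin{conj}[\cite{BMSY}]
Let $M$ be a non-compact $\sigma$-compact manifold. In the Whitney topology, the
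pair $(\HH(M),\HH_c(M))$ is modeled near $\id_M$ on the box and small box powers
of $l_2$, so that $\HH_c(M)$ is an $(l_2\times\IR^\infty)$-manifold.
\end{conj}

A more basic question lies behind both problems. A metrizable space is an ANR
exactly when all its open subsets have the homotopy type of CW complexes
\cite{Ca1}. The space itself may have such a homotopy type without being an ANR,
as Cauty's metric linear space \cite{Ca2} shows. So a negative solution of the
problems above would still leave the following open.

\begin{ques}
Do the group $\Top(n)=\HH(\IR^n)$ and the homeomorphism groups of compact
manifolds have the homotopy type of CW complexes?
\end{ques}

In manifold topology this question is usually avoided by passing to simplicial
sets, as in \cite{KS}. We show that the answer is negative. Call a compact subset
$K$ of a space $X$ {\em large} if $H_j(K;\IQ)\to H_j(X;\IQ)$ is non-zero for
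infinitely many $j$.

\begin{theo}\label{main}
For every odd $n\ge5$, each of the groups $\HH(\IR^n)$, $\HH(S^n)$ and
$\HH(D^{n+1})$ contains a large compact subset. In particular, none of them is
homotopy equivalent to, or dominated by, a CW complex.
\end{theo}

\begin{coro}\label{bundle}
Let $G=\HH(\IR^n)$ or $\HH(S^n)$, where $n\ge5$ is odd. There is a principal
$G$-bundle over a compact metrizable space which is not induced from any
principal $G$-bundle over a CW complex.
\end{coro}

The construction also determines the answer to the local problems in these
dimensions.

\begin{theo}\label{local}
Let $M$ be a manifold of odd dimension $n\ge5$, and let $G$ be $\HH(M)$ or
$\HH_c(M)$ with the compact-open or the Whitney topology. Every neighborhood of
$\id_M$ in $G$ contains an open set which has a large compact subset. Hence $G$ is
not an ANR and is not locally homeomorphic to a locally convex space. In
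particular, the Conjecture above is false in these dimensions.
\end{theo}

Our classes come from Watanabe's surgery \cite{Wa} on a ring of double edges, and
their non-triviality rests on his theorem and on Morlet's. What is new is that
they have representatives with a common modulus of continuity, however long the
ring is. A long chain of surgeries in a handlebody can be cut anywhere. We use
this to assemble its cycle from the cycles of shorter chains in the two halves of
the handlebody. Cutting does not make the handles small. However, a double edge
acts on a handle like a Whitehead clasp, and this lets us exchange a large handle
for a small one at the end of a long thin tube, which can be cut again. These
steps are repeated alternately in the source and in the target. Shrinking by
repeated subdivision goes back to Bing \cite{Bing}, and the alternation recalls
Freedman's approximation theorem for maps of spheres \cite{Fr}.

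We do not treat even $n$, and we do not decide the Question for a general closed
manifold. We also point out a conflict with the literature. Cauty has asserted
that every metrizable locally equiconnected space, and so every locally
contractible metrizable group, is an ``algebraic ANR'' (see \cite{Ca3}). As we
understand that notion, an algebraic ANR has no large compact subset, so
Theorem~\ref{main} contradicts the assertion. We have not examined its proof, and
we do not use it.

The paper is arranged as follows. Section~\ref{basic} collects basic facts.
In Section~\ref{blocks} we formulate an assumption on cycles of diffeomorphisms,
and in Section~\ref{equi} we show that it yields equicontinuous representatives.
The assumption is verified for graph surgery in Section~\ref{graph}. The results
above are deduced in Section~\ref{appl}.

\section{Basic facts on compact sets and chains}\label{basic}

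Throughout, $n=2m+1\ge5$. We use normalized singular chains with rational
coefficients. The {\em support} $|u|$ of a chain is the union of the images of its
simplices.

\begin{lemma}\label{nolarge}
A space has no large compact subset if it is dominated by a CW complex, or is open
in an ANR or in a locally convex space.
\end{lemma}

\begin{proof}
A compact subset of a CW complex lies in a finite subcomplex, and an open subset
of an ANR is dominated by a CW complex. In the last case, a compact set lies in a
finite union of convex open subsets of the space. Such a union has
finite-dimensional homology by the Mayer--Vietoris sequence.
\end{proof}

For a compact $n$-submanifold $W\subset\IR^n$, possibly with corners, let
$\HH_\partial(W)$ and $\DD_\partial(W)$ be the groups of homeomorphisms and
diffeomorphisms of $\IR^n$ which are the identity outside $W$. They have the
uniform and the $C^\infty$-topology, respectively. A smooth embedding $e:W\to W'$
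induces a homomorphism $e_*$, where $e_*(u)$ is $eue^{-1}$ on $e(W)$ and the
identity elsewhere. By the Eilenberg--Zilber product, a chain $e$ of embeddings
induces an operator $e_*$ on chains.

The chains of a topological group $G$ form a differential graded algebra. Brackets
are graded commutators, $\ad(a)u=[a,u]$, and all formulas follow the Koszul sign
rule. Chains in two elementwise commuting subgroups commute. The homology
suspension $\sigma:\widetilde H_j(G)\to H_{j+1}(BG)$ vanishes on products of reduced
classes, and commutes up to sign with the operators $e_*$.

\begin{lemma}\label{susp}
Let $u$ and $y$ be cycles of positive degree in two commuting subgroups of $G$,
and let $y=\partial a$ in $G$. Then $[a,u]$ is a cycle, and its suspension is the
image of $\pm\,\sigma u\times\sigma y$ in $H_*(BG)$.
\end{lemma}

\begin{proof}
We have $\partial[a,u]=[y,u]=0$. In the bar complex the cross product is the
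shuffle product $[u|y]\pm[y|u]$. Up to signs, its difference from the one-letter
chain $[a,u]$ is the boundary of $[u|a]\pm[a|u]$.
\end{proof}

\section{Blocks and collapsible cycles}\label{blocks}

\subsection{Blocks}
Consider the tube $\IR\times D^{n-1}$ with coordinates $(x_1,x')$. A {\em right
end} consists of the half-tube $\{x_1\le-\frac18\}$ and some thickened spheres in
$\{|x_1|<\frac18\}$, called {\em leaves}, joined to the half-tube by thin stalks.
The half-tube $\{x_1\le\frac18\}$ is the {\em filled} right end. Embeddings of right
ends are required to be the identity on $\{x_1\le-\frac14\}$. Left ends are defined
symmetrically. We write $X_\circ$ for an end with a single circle leaf.

Fix a right end $X$ and a disjoint left end $X'$, each with one leaf $S^m$, such
that the two leaves form a Hopf link. For integers $s<t$ define the {\em block}
$$V[s,t]=(X'+s)\cap(X+t),\qquad C[s,t]=C_*(\DD_\partial(V[s,t])).$$
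A round bracket, as in $V(s,t]$, means that the end on that side is filled. We
then say that the block is {\em open} on that side. Disjointness of supports gives
the following rule.
\begin{equation}\label{rule}
\parbox{0.85\textwidth}{Chains on two blocks commute if their intervals are disjoint,
or meet only in an endpoint at which neither block is open.}
\end{equation}
Increasing diffeomorphisms of $\IR$ act on the tube through $x_1$, and so on chains
by conjugation.

Put $V=V[0,6]$ and $C=C[0,6]$. Define the {\em height} $p$ to be $0$ for $x_1\le2$,
$(x_1-2)/2$ for $2\le x_1\le4$, and $1$ for $x_1\ge4$. A map $f$ between subsets of the
tube is {\em level} if $p\circ f$ factors through $p$, and {\em flat} if $f$ itself
factors through $p$. A composite of level maps is level, and it is flat if one
factor is flat.

\begin{definition}\label{coll}
Let $e_\omega:X_\circ\to X$ (or $X_\circ\to X_\circ$) be a compact family of embeddings
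of right ends, translated by $6$. It is {\em collapsible} if on the part
$\{x_1\ge3\}$ it extends to a homotopy $e_{\omega,t}$, $0\le t\le1$, of level maps into
the same part of the target, such that
\begin{itemize}
\item[(i)] for $t<1$ the maps are embeddings, continuous in the $C^\infty$-topology;
\item[(ii)] $e_{\omega,t}(x_1,x')=(x_1,(1-t)x')$ near $x_1=3$;
\item[(iii)] each $e_{\omega,1}$ is flat.
\end{itemize}
A {\em collapsible cycle} is a linear combination of images of cycles under
collapsible families. Left ends are treated symmetrically.
\end{definition}

Following a collapsible cycle by any cycle of embeddings of ends gives a
collapsible cycle. By (ii), collapses of the two ends fit together to a collapse of
a whole block.

\subsection{Brunnian cycles}

\begin{assumption}\label{ass}
For an even integer $\delta>0$ we are given chains
$$y\in C[0,1],\qquad a\in C(0,1],\qquad b\in C[0,1),\qquad d\in C(0,1)$$
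of degrees $\delta-1$, $\delta$, $\delta$, $\delta+1$, with the following properties.
\begin{itemize}
\item[(1)] $\partial a=\partial b=y$ and $\partial d=a-b$.
\item[(2)] $a=e^R_*a_0+w_0$ and $b=e^L_*b_0$. Here $e^R,e^L$ are collapsible cycles at the
right and left end, $a_0,b_0$ are chains on the blocks in which that end is replaced by
$X_\circ$, and $w_0$ consists of diffeomorphisms supported in $\{\frac14<x_1<\frac34\}$.
\end{itemize}
\end{assumption}

We call $y,a,b,d$ {\em letters}, and translate them to any interval $[j,j+1]$. Fix
diffeomorphisms $\rho,\lambda$ of $\IR$ such that
\begin{align*}
\rho(x)&=x\ \ (x\le5),&\rho(x)&=x-1\ \ (x\ge6\tfrac34),\\
\lambda(x)&=x\ \ (x\ge1),&\lambda(x)&=x+1\ \ (x\le-\tfrac34).
\end{align*}
Define operators on $C$ by
\begin{align*}
R&=\rho\circ\ad a,&\Phi^R&=\rho\circ\ad d&&\text{(letters on $[6,7]$)},\\
L&=\lambda\circ\ad b,&\Phi^L&=-\lambda\circ\ad d&&\text{(letters on $[-1,0]$)}.
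\end{align*}
By \eqref{rule}, $L$ and $R$ are commuting chain maps $C\to C$ of degree $\delta$. The
operators $\Phi^R:C\to C[0,6)$ and $\Phi^L:C\to C(0,6]$ commute with $L$ and $R$
respectively, and
$$[\partial,\Phi^R]=R,\qquad[\partial,\Phi^L]=L.$$
Let $\bar y\in C$ be obtained from $y$ by stretching the middle half of $[0,1]$. The
next section proves the following.

\begin{theorem}\label{tame}
Under Assumption~\ref{ass}, the cycles $R^{N-1}\bar y$ $(N\ge1)$ are homologous in
$\DD_\partial(V)$ to cycles $u_N$ whose supports all lie in one compact subset of
$\HH_\partial(V)$.
\end{theorem}

\section{Equicontinuous cycles}\label{equi}

\subsection{A complex of power series}
Let $z$ have degree $-\delta$, and let $\alpha,\beta$ be exterior variables of degree $-1$.
Put
$$\KK=zC[[z]]\otimes\Lambda(\alpha,\beta),\qquad
\nabla=\partial+\alpha(1-zL)+\beta(1-zR).$$
Then $\nabla^2=0$. If $\partial_\alpha,\partial_\beta$ denote the odd derivatives, then
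\begin{equation}\label{unit}
[\nabla,\partial_\alpha]=1-zL,\qquad[\nabla,\partial_\beta]=1-zR.
\end{equation}
As $1-zR$ is invertible, $\KK$ is acyclic. The support of an element of $\KK$ is the
union of the supports of its coefficients. It is compact for a polynomial.

We need a formal model for products of letters. Let $\W_N$ be the complex spanned by
the products, in any order, of one letter on each of the intervals
$[0,1],\dots,[N-1,N]$, modulo the commutation rule \eqref{rule}. The letter on $[0,1]$
is not allowed to be open on the left, nor the letter on $[N-1,N]$ on the right. Let
$\mathcal R_N$ be the convex set of diffeomorphisms of $\IR$ which are the identity
for $x\le\frac14$ and the translation by $6-N$ for $x\ge N-\frac14$. Conjugation defines
a chain map
$$C^f_N=C_*(\mathcal R_N)\otimes\W_N\longrightarrow C.$$
The operators $L,R$ lift by the same formulas. So we obtain a complex
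$$\KK^f=\textstyle\bigoplus_{N\ge1}z^NC^f_N\otimes\Lambda(\alpha,\beta)$$
which maps to the polynomials in $\KK$.

\begin{lemma}\label{words}
The homology of $C^f_N$ is one-dimensional. It is generated by $R^{N-1}\bar y$, and for
$N=3$ also by $[[d_2,y_1],y_3]$, where subscripts indicate positions.
\end{lemma}

\begin{proof}
Let $\W^r_N,\W^l_N,\W^{lr}_N$ be the variants of $\W_N$ in which the right side, the left
side, or both may be open. For $N=1$ they have bases $\{y,b\}$, $\{y,a\}$, $\{y,a,b,d\}$
and are acyclic. Divide the positions into the first $i$ and the last $j$. Only the
two middle letters can obstruct moving one group past the other. Hence
multiplication in the two orders gives an exact sequence
$$0\to\W_i\otimes\W_j\to(\W^r_i\otimes\W^l_j)^{\oplus2}\to\W_{i+j}\to0,$$
and there are similar sequences for the variants. By induction all variants are
acyclic, and the connecting map is an isomorphism from $H_*(\W_{i+j})$ to
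$H_*(\W_i)\otimes H_*(\W_j)$. If $w\in\W_j$ is a cycle, $v\in\W^r_i$ and
$\partial v\in\W_i$, it sends $[v,w]$ to $\pm\partial v\otimes w$. The same holds with the
sides exchanged. This gives the stated generators.
\end{proof}

Since $\partial[b_1,a_2]=[b_1,y_2]-[a_2,y_1]$, there is $\theta\in C^f_2$ with
$\partial\theta=L\bar y-R\bar y$. Thus
$$E=z(\alpha+\beta)\bar y+z^2\alpha\beta\theta$$
is a cycle of degree $-2$. By Lemma~\ref{words}, the homology of $\KK^f$ with respect
to $\partial$ is $z\IQ[z]\otimes\Lambda(\alpha,\beta)$, with $z\IQ[z]$ in degree $-1$. The
induced differential is $(\alpha+\beta)(1-z)$, and there is no room for further
differentials. Consequently:
\begin{equation}\label{detect}
\parbox{0.85\textwidth}{A cycle of degree $-2$ in $\KK^f$, with no term free of
$\alpha,\beta$ and with $\alpha$-coefficient of class $\sum_Nc_Nz^NR^{N-1}\bar y$, is
homologous to $(\sum_Nc_N)E$.}
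\end{equation}

Let $\U$ be the set of $U\in\KK$ of degree $-1$ with $\nabla U=E$. It is non-empty and
$z$-adically complete. If $\sum z^Nu_N$ is the part of $U\in\U$ free of $\alpha,\beta$, then
the $u_N$ are cycles. The $\beta$-coefficient of $\nabla U=E$ shows that $u_1\sim\bar y$ and
$u_{N+1}\sim Ru_N$. So we must find $U\in\U$ whose support is relatively compact in
$\HH_\partial(V)$.

\subsection{Substitutions}

\begin{definition}
A {\em substitution} is a $z$-adic contraction $F:\U\to\U$ together with a compact
set of tuples $(g;e_1,\dots,e_r)$, with $r\ge0$ bounded, as follows. Each $g$ lies in
$\DD_\partial(V)$, the $e_i:V\to V$ are embeddings with disjoint images, and for every
$U\in\U$ each element of $|F(U)|$ has the form
\begin{equation}\label{form}
h=e_{1*}(v_1)\cdots e_{r*}(v_r)\,g,\qquad v_i\in|U|,
\end{equation}
for one of these tuples. We call the $e_i$ the {\em target embeddings} and the
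$g^{-1}e_i$ the {\em source embeddings} of $F$.
\end{definition}

A composite of substitutions is a substitution. Its target embeddings are
composites of target embeddings, in the same order, and likewise for source
embeddings. In \eqref{form} we have, in the uniform metric,
\begin{equation}\label{near}
\operatorname{dist}(h,g)\le\max_i\diam e_i(V),\qquad
\operatorname{dist}(h^{-1},g^{-1})\le\max_i\diam g^{-1}e_i(V).
\end{equation}

\begin{lemma}[Cutting]\label{cut}
For each $\eta>0$ there is a substitution each of whose target embeddings $e$
satisfies $|p\circ e-(i+p)/2|\le\eta$ for some $i\in\{0,1\}$. There is also a
substitution whose source embeddings have this property.
\end{lemma}

\begin{proof}
(1) {\em Products.} Given chains $u,w$ on $V$, possibly open on the sides facing each
other, we place $u$ on $[0,6]$ and $w$ on $[6,12]$. When a letter is inserted on $[6,7]$,
we place $w$ on $[7,13]$ instead. Put
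$$\Pi_1(u\otimes w)=uw,\qquad\Pi_2(u\otimes w)=(-1)^{\deg u\deg w}wu,$$
and write $\Pi$ for both when $u$ and $w$ commute. Let $\xi_0=\rho$ and
$\xi_1(x)=\lambda(x-7)+6$. The linear path $\xi_s$ between them is the identity for
$x\le5$ and the translation by $-1$ for $x\ge8$. It gives a prism operator $\mathsf h$ with
$[\partial,\mathsf h]=\xi_1-\xi_0$. On $C\otimes C$ we have, for $i=1,2$,
\begin{equation}\label{ids}
\begin{aligned}
\Pi_i(\Phi^R\otimes1)&=\xi_0\Pi_i(\ad d\otimes1),\\
\Pi_i(1\otimes\Phi^L)&=-\xi_1\Pi_i(1\otimes\ad d),\\
\Pi_i(\ad d\otimes1+1\otimes\ad d)&=\ad d\circ\Pi,\\
[\partial,\Pi_i(\ad d\otimes1)]&=\ad a\circ\Pi.
\end{aligned}
\end{equation}
Choose a diffeomorphism $\mu$ of $\IR$ which is the identity for $x\le2$ and the
translation by $-6$ for $x\ge10$, and such that $p(\mu(x))$ is within $\eta$ of
$(p(x)+p(x-6))/2$. On all the products above, after applying $\mu$, the operator $L$
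acts through the factor $u$ and $R$ through the factor $w$.

Let $\epsilon_\alpha,\epsilon_\beta$ be the maps which set $\alpha=0$ and $\beta=0$, and put
$$\Psi^R=z\Phi^R\epsilon_\beta+\partial_\beta,\qquad
\Psi^L=z\Phi^L\epsilon_\alpha+\partial_\alpha.$$
The values of $\Psi^R$ are free of $\beta$, and on them $\nabla$ means $\partial+\alpha(1-zL)$.
Similarly, on the values of $\Psi^L$ it means $\partial+\beta(1-zR)$. Then
$[\nabla,\Psi^R]=\epsilon_\beta$ and $[\nabla,\Psi^L]=\epsilon_\alpha$. Define
$\IQ[[z]]$-bilinear maps $\KK\otimes\KK\to\KK$ of degree $2$ by
$$\Xi_i=\mu\,\Pi_i(\Psi^R\otimes\Psi^L)
-z\,\mu\,\mathsf h\,\Pi_i(\ad d\otimes1)(\epsilon_\beta\otimes\epsilon_\alpha).$$
By \eqref{ids}, both $[\nabla,\Xi_1]$ and $[\nabla,\Xi_2]$ equal
$$P=\mu\,\Pi(\epsilon_\beta\otimes\partial_\alpha-\partial_\beta\otimes\epsilon_\alpha)
+z\,\mu\,(\mathsf h\ad a-\xi_1\ad d)\,\Pi(\epsilon_\beta\otimes\epsilon_\alpha).$$
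In particular $c=\Xi_1-\Xi_2$ is a chain map.
\smallskip

(2) {\em The square of $E$.} These formulas use only \eqref{rule} and
reparametrizations, so they hold in $\KK^f$. At $\beta=0$ we have $\epsilon_\alpha E=0$ and
$\Psi^LE=z\bar y$. Also $\Psi^RE=z\bar y-z^2\alpha(\Phi^R\bar y+\theta)$. Since $\bar y$ and
$\theta$ commute with the neighboring $\bar y$, we get
$$c(E\otimes E)|_{\beta=0}=\pm z^3\alpha\,\mu[\Phi^R\bar y,\bar y].$$
The last cycle is a reparametrization of $[[d_2,y_1],y_3]$. By Lemma~\ref{words} and
\eqref{detect}, there are a rational number $\kappa\ne0$ and a polynomial $Q\in\KK$ with
$\nabla Q=E-\kappa\,c(E\otimes E)$.
\smallskip

(3) {\em The substitutions.} For $U\in\U$ we have
\begin{align*}
\nabla P(U\otimes U)&=P(U\otimes E)-P(E\otimes U),\\
\nabla\Xi_i(U\otimes E)&=\Xi_i(E\otimes E)+P(U\otimes E),\\
\nabla\Xi_i(E\otimes U)&=\Xi_i(E\otimes E)+P(E\otimes U).
\end{align*}
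Therefore the following elements lie in $\U$:
\begin{align*}
S(U)&=Q+\kappa\big(\Xi_1(U\otimes E)-\Xi_2(E\otimes U)-P(U\otimes U)\big),\\
S'(U)&=Q-\kappa\big(\Xi_2(U\otimes E)-\Xi_1(E\otimes U)-P(U\otimes U)\big).
\end{align*}
Both maps are contractions, because $U$ and $E$ are divisible by $z$.

In $P(U\otimes U)$ the two factors from $|U|$ have disjoint supports, and their product
is multiplied by at most one letter. In $\Xi_1(U\otimes E)$ and $\Xi_2(E\otimes U)$ there
is one factor from $|U|$, and at most one letter stands to its left. All factors not
taken from $|U|$ range over fixed compact sets. Thus $S$ is a substitution. Each of its
target embeddings is the placement of $V$ on the left or on the right, followed by
$\mu$ or by $\mu\xi_s\psi$, where $\psi$ is the identity or lies in the support of a letter
on $[6,7]$. Now $\psi$ preserves $5\le x_1\le8$ and is the identity elsewhere, $\xi_s$ carries
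this interval onto $[5,7]$, and $p\mu$ is within $\eta$ of $\frac12$ on $[4,8]$. The required
estimate follows.

In $S'(U)$ at most one letter stands to the right of the factors from $|U|$. So the
same estimate holds for its source embeddings.
\end{proof}

\begin{lemma}[Thinning]\label{thin}
For each $\e>0$ there are $\eta>0$ and a substitution whose target and source
embeddings send every set $A\subset V$ with $\diam p(A)\le\eta$ to a set of diameter less
than $\e$.
\end{lemma}

\begin{proof}
In the definitions of $L$ and $R$, the embeddings in $e^L,e^R$ are the identity on $V$,
and $w_0$ commutes with $C$. Hence $LR=e_*O$. Here $e$ is the product of $e^L$ and $e^R$,
placed at the ends of $V$, and $O=\pm\lambda\rho\ad(b_0)\ad(a_0)$. Running the collapse of
$e$ up to a time $t<1$ gives
$$LR=\Theta+[\partial,\Upsilon],$$
where $\Theta$ is $O$ followed by the time-$t$ stage of the collapse, and $\Upsilon$ is $O$
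followed by a prism operator.

Each of $L,R,\Theta,\Upsilon$ changes supports by maps $v\mapsto f_*(v)g$, with $(g;f)$ in a
compact set. All the maps $f$ and $g^{-1}f$ lie in a set $\mathcal E$ of level maps
$V\to V$ which is compact in the uniform topology and independent of $t$. For $\Theta$ they
come uniformly close to flat members of $\mathcal E$ as $t\to1$.

By \eqref{unit}, the chain map
$$\mathsf T=z^2(LR-[\nabla,\Upsilon])
=z^2\big(\Theta+z\alpha[L,\Upsilon]+z\beta[R,\Upsilon]\big)$$
is homotopic to the identity. So $1-\mathsf T^3=[\nabla,\mathsf k]$ for an operator $\mathsf k$
which is polynomial in $z$. Then $F(U)=\mathsf T^3U+\mathsf kE$ is a substitution.

There are only two exterior variables, so every term of $\mathsf T^3$ contains $\Theta$. Each
term has at most five factors among $L,R,\Theta,\Upsilon$. Let $\mathcal F$ be the set of
composites of at most five members of $\mathcal E$, at least one of them flat. It is a compact
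set of flat maps. Hence there is $\eta>0$ such that $\diam p(A)\le\eta$ implies
$\diam f(A)<\e/3$ for all $f\in\mathcal F$. For $t$ near $1$, every target or source
embedding of $F$ is within $\e/3$ of a member of $\mathcal F$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{tame}]
Take the first substitution of Lemma~\ref{cut} with constant $\eta'$, and iterate it $k$
times. The target embeddings $e$ of the iterate satisfy $\diam p(e(V))\le2^{-k}+4\eta'$.
Composing on the outside with a substitution from Lemma~\ref{thin}, we get
substitutions whose target embeddings have arbitrarily small images. The same holds for
source embeddings.

The embeddings of any one substitution are equicontinuous. So we can choose
$F_1,F_2,\dots$ inductively in such a way that, for $G_k=F_1\circ\dots\circ F_k$, the target
embeddings have images of diameter less than $1/k$ when $k$ is odd, and the source
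embeddings do when $k$ is even.

Fix $U_0\in\U$. As the $F_k$ are contractions, $G_k(U_0)$ converges $z$-adically to some
$U\in\U$, and $U\in G_k(\U)$ for every $k$. By \eqref{near}, $|U|$ lies within $1/k$ of a
compact set for each odd $k$, and $|U|^{-1}$ does for each even $k$. Both sets are thus
totally bounded in the uniform metric, and so $|U|$ has compact closure in
$\HH_\partial(V)$.
\end{proof}

\section{Graph surgery and nooses}\label{graph}

\subsection{Graph surgery}
We recall Watanabe's construction (\cite{Wa}; see also \cite[\S2]{BW}). Embed a connected
trivalent graph $\Gamma$ with $2k$ vertices in $D^n$, and replace the middle of each edge by
a Hopf link of $m$-spheres. Each vertex then thickens to a handlebody with three leaves,
which is the complement of a trivial string link of three $m$-discs in a ball. A
{\em $Y$-surgery} replaces it by the complements of an $S^{m-1}$-family of string links.
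This family is obtained by slicing the first component of the Borromean string link
$D^{2m-1}\sqcup D^m\sqcup D^m\subset D^n$ into $m$-discs. Surgery at all vertices gives a disc
bundle over $(S^{m-1})^{2k}$, and so a class
$$[E^\Gamma]\in H_{k(n-3)}(B\DD_\partial(D^n)).$$
At each vertex we are free to choose the edge which corresponds to the sliced
component. We call its leaf the {\em first leaf}.

\begin{theorem}[{\cite[Theorem 3.1]{Wa}; see \cite[Theorems 1.1, 1.3]{BW}}]\label{wat}
Let $k\ge2$. The class $[E^\Gamma]$ is the Hurewicz image of a rational homotopy class on
which Kontsevich's characteristic class is a non-zero multiple of the class of $\Gamma$ in
the space of vertex-oriented trivalent graphs modulo the AS and IHX relations.
\end{theorem}

The space $B\DD_\partial(D^n)$ is an H-space, so its rational Hurewicz map is injective. Call
two vertices joined by a double edge a {\em bubble}. The $\mathfrak{so}(3)$ weight system takes
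the value $\pm3\cdot2^k$ on a ring of $k$ bubbles. Thus $[E^\Gamma]\ne0$ for these rings.

We also use the {\em $Y'$-surgery}, defined by the unsliced Borromean string link. Its
handlebody has leaves $S^1,S^m,S^m$. It is parametrized by the $0$-cycle
$(\text{surgery})-(\text{no surgery})$. The links involved are Brunnian. Hence both kinds of
surgery become trivial, relative to the boundary, when a standard disc capping one leaf is
added to the handlebody.

\begin{lemma}\label{attach}
{\rm(1)} Let $W\subset W'$, and consider a $Y$- or $Y'$-surgery in $W'\setminus W$, one of whose
leaves is capped by a standard disc in $W'$. The map
$H_*(B\DD_\partial(W))\to H_*(B\DD_\partial(W'))$ given by adding this surgery is induced by a
cycle of embeddings $W\to W'$. These embeddings are the identity away from the handlebody
and the disc.

{\rm(2)} There is a family $\ell_s:X_\circ\to X$, $s\in S^{m-1}$, such that $Y$-surgery is
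$Y'$-surgery performed on the handlebody whose circle leaf is placed by $\ell_s$ in the first
leaf.
\end{lemma}

\begin{proof}
(1) The surgery turns $W'$ into a trivial bundle, which contains a copy of $W$ in each fiber.
A trivialization gives the embeddings.

(2) Perform $Y'$-surgery inside a ball. The ball is unchanged, and a trivial string link
$A\sqcup A'\sqcup A''$ whose components pass through the three leaves becomes the Borromean one.
Slice $A\cong D^{2m-1}$ into $m$-discs. Close up this family to an $S^{m-1}$-family $A_s$ by
discs which pass outside the circle leaf and are not affected by the surgery. After the
surgery, $A_s\sqcup A'\sqcup A''$ is the family defining $Y$-surgery. Before the surgery, $A_s$ is a
disc swinging once round the circle leaf. It is made constant by a family of ambient
isotopies supported near that leaf. These isotopies move the leaf in the complement of a
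fixed $m$-disc, and so define $\ell_s$.
\end{proof}

\subsection{Nooses}
Let $k\in\IZ$. Take a path $\gamma$ in $X_\circ$ which starts along the axis of the tube, runs
$k$ times round the leaf, and ends by meeting itself perpendicularly at a point $o$. It has no
other double point, and both strands are straight near $o$. For small $r>0$, embed $X_\circ$ in
itself as follows. Taper the tube to radius $r$, lay it along $\gamma$ until it is $10r$ from
the end, and put there a copy of the stalk and leaf scaled by $r$. Now let a finger of this
small circle swing round the earlier strand near $o$, sweeping out its meridian sphere
$S^{n-2}$. We call the resulting $S^{n-3}$-family $\nu_k$ a {\em noose}.

A noose is collapsible. Indeed, let $r\to0$ and scale the rest of the tube radially by $1-t$.
At the same time slide the tube along $\gamma$, so that the part $\{p=1\}$ ends up within $O(r)$
of $o$. These maps are level, and their limit is a path composed with $p$. For the same
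reason, a compact family of embeddings is collapsible if it varies only the framing of a small
circle at the tip of the tube.

Let $f$ be a family of embeddings $X_\circ\to X_\circ$ which are trivial on $\pi_1$, parametrized
by a closed connected oriented manifold $B$ of dimension $n-3$. The part $\{x_1\ge-\frac14\}$ of
$X_\circ$ is $S^1\times D^{n-1}$. Lift the image of this part to the universal cover
$\IR\times D^{n-1}\subset\IR^n$. The translates of the lift are disjoint. For $k\ne0$, let
$\lk_k(f)$ be the degree of the Gauss map $B\times S^1\times S^1\to S^{n-1}$ between the lifted
circle leaf and its $k$-th translate.

\begin{lemma}\label{dax}
If $\lk_k(f)=0$ for all $k\ne0$, then the cycle $f$ is homologous to a collapsible cycle.
\end{lemma}

\begin{proof}
Restriction to the core of the $1$-handle identifies the space of embeddings of $X_\circ$, up to
weak equivalence, with the space of framed arcs in $S^1\times D^{n-1}$ with fixed ends. We use
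Dax's theorem (\cite{Dax}; see \cite[Theorem 1.1]{Kos}) for the component of unframed
null-homotopic arcs. This component is $(n-4)$-connected, and its group $\pi_{n-3}=H_{n-3}$ is
free abelian on $\IZ\setminus\{0\}$. The coordinate $c_k$ is the signed number of double points
with double point loop $k$ in a generic null-homotopy through immersed arcs.

Counting the same crossings in the universal cover gives $\lk_k=\pm c_k\pm c_{-k}$. For the noose
$\nu_k$, $k>0$, pull the swinging finger through the tube. It crosses the two strands of the arc in
the tube, one of which comes before the finger and one after it. So $c_k=\pm1$, $c_{-k}=\pm1$, and
the other coordinates vanish. Moreover all linking numbers of $\nu_k$ vanish, since the lifts of
its circle lie in disjoint balls. Hence the nooses span the common kernel of the $\lk_k$.

Subtract from $f$ a combination of nooses, framed so as to lie in the same component as $f$, to
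make its unframed class zero. By the Serre spectral sequence, the remainder comes from the space of
framings of one arc. Such a cycle is homologous to a collapsible one, as noted above.
\end{proof}

\subsection{Chains of bubbles}

\begin{proposition}\label{exist}
There are chains satisfying Assumption~\ref{ass} with $\delta=4(n-3)$, and a cycle $\iota$ of
embeddings $V\to D^n$ of degree $q\ge n^2$, such that $\sigma(\iota_*R^{N-1}\bar y)\ne0$ for all $N\ge1$.
\end{proposition}

\begin{proof}
Place a row of four bubbles in $V[0,1]$, with its two outer leaves equal to the leaves of the block.
At each vertex, take the first leaf on the edge which is not doubled. Surgery gives a class
$\mathbf y\in H_\delta(B\DD_\partial(V[0,1]))$.
\smallskip

(1) Consider only the two middle bubbles, with $Y'$-surgeries at their two outer vertices. They
define a class $\mathbf y_0$ for the block with two ends $X_\circ$. A single $Y$-surgery is a bundle
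over a sphere, so its class is a suspension. Adding the other three vertices one at a time by
Lemma~\ref{attach}\,(1), we get $\mathbf y_0=\sigma y_0$ for a cycle $y_0$.

Let $X_2$ be the end with two leaves $S^m$. By Lemma~\ref{attach}, we pass from $\mathbf y_0$ to
$\mathbf y$, up to sign, by applying at each end the cycles
$$X_\circ\xrightarrow{\ \ell_s\ }X\xrightarrow{\ f_t\ }X_2
\xrightarrow{\ g_+-g_-\ }X_\circ\xrightarrow{\ \ell\ }X.$$
Here $f_t$, $t\in S^{m-1}$, adds the inner vertex of the outer bubble. The embeddings $g_\pm$ add its
outer vertex as a $Y'$-surgery.

Each family $g_\pm f_t\ell_s$ is parametrized by $S^{m-1}\times S^{m-1}$, of dimension $n-3$. As $X_2$ is
simply connected, the family is trivial on $\pi_1$, and its Gauss maps factor through $X_2\times X_2$. We
have $H^{n-1}(X_2\times X_2)=H^m(X_2)\otimes H^m(X_2)$. The map
$S^{m-1}_s\times S^{m-1}_t\times S^1\to X_2$ factors through $S^{m-1}_t\times X$, and
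$H^m(S^{m-1}_t\times X)=H^m(X)$. So every class in $H^m(X_2)$ pulls back to a multiple of
$[S^{m-1}_s]^*\times[S^1]^*$. The product of two such classes contains $[S^{m-1}_s]^*$ twice and is zero.
Thus all $\lk_k$ vanish. By Lemma~\ref{dax}, the composite displayed above is homologous to a
collapsible cycle $e$.
\smallskip

(2) Let $j$ be the inclusion of $X$ in the filled end. Let $i$ compress the filled end into the
half-tube in $X$, so that $ji$ is isotopic to the identity. Put $e^R=e-ije$. This cycle is collapsible,
and $je^R$ is null-homologous. Define $e^L$ in the same way at the left end, and put $y=e^L_*e^R_*y_0$.

Filling either leaf of the block makes the surgery at the adjacent vertex trivial, and so kills
$\mathbf y$. Therefore $\sigma y=\pm\mathbf y$.

The cycle $e^L_*y_0$ bounds once the left end is filled. So $y=\partial(e^R_*a_0)$ for a chain $a_0$ as in
Assumption~\ref{ass}. Likewise $y=\partial b$ with $b=e^L_*b_0$. The block $V(0,1)$ is a ball, so the cycle
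$b-e^R_*a_0$ is homologous in it to a cycle $w_0$ of diffeomorphisms supported in a small central ball.
Then $a=e^R_*a_0+w_0$ satisfies $a-b=\partial d$ for some $d$. This verifies Assumption~\ref{ass}.
\smallskip

(3) By Lemma~\ref{susp} and induction, $\pm\sigma(R^{N-1}\bar y)$ is the class of surgery on a row of $4N$
bubbles in $V$. Fix $k_0$ with $q=k_0(n-3)\ge n^2$, and close the row to a ring $\Gamma$ in $D^n$ by $k_0$
further bubbles. Adding their vertices one at a time by Lemma~\ref{attach}\,(1) gives a cycle $\iota$ of
degree $q$, which does not depend on $N$. We obtain $\sigma(\iota_*R^{N-1}\bar y)=\pm[E^\Gamma]\ne0$.
\end{proof}

\section{Homeomorphism groups of Euclidean spaces and manifolds}\label{appl}

\subsection{Euclidean spaces and spheres}
Let $\GG$ be the space of topological embeddings $(\IR^n,0)\to(\IR^n,0)$ with the compact-open topology.
Let $\GG^\infty\simeq O(n)$ be the space of smooth ones with the $C^\infty$-topology. By Kister's theorem
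\cite{Kis}, the inclusion in $\GG$ of the group of homeomorphisms fixing $0$ is a homotopy equivalence.
So $\GG\simeq\HH(\IR^n)$.

For a map $h$ write $h^x(v)=h(x+v)-h(x)$. For $h\in\HH_\partial(D^n)$ this depends continuously on
$x\in S^n=\IR^n\cup\{\infty\}$, where $h^\infty=\id$. Let $h_t$ be the Alexander isotopy from $\id$ to $h$.
The map $(t,x,h)\mapsto(h_t)^x$ induces
$$\scan:H_j(\DD_\partial(D^n))\longrightarrow H_{j+n+1}(\GG,\GG^\infty)\cong H_{j+n+1}(\GG)
\qquad(j\ge n^2).$$
Morlet's theorem (\cite[\S4]{BL}, \cite[Essay V]{KS}) states that for $n\ge5$ the same map induces
isomorphisms $\pi_j(\DD_\partial(D^n))\cong\pi_{j+n+1}(\GG,\GG^\infty)$.

\begin{lemma}\label{morlet}
If $w$ has degree $j\ge n^2$ and $\sigma w\ne0$, then $\scan(w)$ is non-zero. It is the Hurewicz image of
a rational homotopy class.
\end{lemma}

\begin{proof}
A product of two reduced classes can be represented with its factors in disjoint balls. Use the
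Alexander isotopy in each ball, and restrict all embeddings to a small neighborhood of $0$. The resulting
relative cycle is a sum of two parts, each independent of one factor. So $\scan$ vanishes on such
products, as does $\sigma$.

By the Milnor--Moore theorem \cite{MM}, $w$ is a sum of such products and a rational spherical class,
which must be non-zero. Morlet's theorem takes it to a non-zero element of $\pi_{j+n+1}(\GG)\otimes\IQ$,
since $O(n)$ has no rational homotopy in these degrees. Finally, $\GG$ has the homotopy type of a group,
so its rational Hurewicz map is injective.
\end{proof}

Let $\iota$ be the cycle of Proposition~\ref{exist}. It is carried by a family $\iota_\omega$ parametrized by
a finite complex $B$. After an isotopy, we may assume that this family extends to embeddings in $D^n$ of
a collar neighborhood $V^+$ of $V$.

\begin{lemma}\label{transfer}
For each compact set $\K\subset\HH_\partial(V)$ there are a compact set $\K'\subset\GG$ and linear maps
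$\vartheta:H_j(\K)\to H_{j+q+n+1}(\K')$ with the following property. If $u$ is a cycle in $\DD_\partial(V)$
with support in $\K$, then $\vartheta[u]$ represents $\scan(\iota_*u)$.
\end{lemma}

\begin{proof}
Fix a collar neighborhood $V_1$ of $V$ in the interior of $V^+$. For $(x,\omega,h)\in S^n\times B\times\K$
we define a path in $\GG$ in three stages.

The first stage is given by the Alexander isotopy, and goes from $\id$ to $(\iota_{\omega*}h)^x$. In the
second stage, precompose with a smooth isotopy from $\id$ to an embedding $\tau$ of $\IR^n$ in a small
ball about $0$. The result is $\tau$ unless $x=\iota_\omega(v)$ with $v\in V_1$. In that case it is
$$\iota_\omega^{h(v)}\circ h^v\circ(\iota_\omega^v)^{-1}\circ\tau.$$
In the third stage, deform each $\iota_\omega^v$ to its derivative by scaling, and then to an orthogonal map
$A_\omega(v)$ by the Gram--Schmidt process. Since $\K$ is equicontinuous, all the composites are defined
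if the ball is small enough. They equal $\tau$ for $v\in\partial V_1$. The path ends at
$A_\omega(h(v))\circ h^v\circ A_\omega(v)^{-1}\circ\tau$.

For a compact space $Z$ with a map to $\K$, let $\Delta$ be the diagonal of $O(n)^2$ and put
$$Q(Z)=\big(O(n)^2\times V_1\times Z\big)\big/\big(\Delta\times\partial V_1\times Z\big).$$
The end point of the path factors through maps $S^n\times B\times Z\to Q(Z)\to\GG$. Thus we get a map to
$\GG$ from the mapping cone $T(Z)$ of the first map, natural in $Z$. Let $\K'$ be the image of $T(\K)$.

Let $Z$ be a finite complex of dimension at most $j+1$. Then $\dim Q(Z)\le n^2+j+1<j+q+n$, and so
$$H_{j+q+n+1}(T(Z))\cong H_{j+q+n}(S^n\times B\times Z).$$
For $u\in H_j(Z)$, let $\vartheta(u)$ be the image in $\K'$ of the class corresponding to
$[S^n]\times\iota\times u$. Every $j$-cycle in $\K$, and every homology between such cycles, comes from a
complex $Z$ of this kind. Hence $\vartheta$ is well defined on $H_j(\K)$.

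If $Z$ maps continuously to $\DD_\partial(V)$, then the last two stages and $Q(Z)$ map to $\GG^\infty$. So
$\vartheta(u)$ represents $\scan(\iota_*u)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Apply Theorem~\ref{tame} to the chains of Proposition~\ref{exist}. We get cycles $u_N$ of degree $N\delta-1$,
supported in one compact set $\K\subset\HH_\partial(V)$, with $\sigma(\iota_*u_N)\ne0$. The classes
$\scan(\iota_*u_N)$ are non-zero by Lemma~\ref{morlet}, and come from one compact set $\K'$ by
Lemma~\ref{transfer}. So $\K'$ is large in $\GG$. Its image under a homotopy equivalence is large in
$\HH(\IR^n)$.

The fibration $\HH(\IR^n)\to\HH(S^n)\to S^n$ shows that the inclusion is injective on rational homotopy groups
in degrees above $n$. Our classes are rationally spherical, so they remain non-zero in the homology of the
group $\HH(S^n)$. By coning, $\HH(S^n)$ is a retract of $\HH(D^{n+1})$. The last assertion follows from
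Lemma~\ref{nolarge}.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{bundle}]
Let $K\subset G$ be a large compact set. Use the inclusion as the clutching function of a bundle over the
suspension of $K$. Suppose that this bundle is induced from a bundle over a CW complex $Y$. Lifting the images
of the meridians shows that the inclusion $K\to G$ factors, up to homotopy, through the space of paths between
two points of $Y$. That space has the homotopy type of a CW complex \cite{Mil}, so $K$ cannot be large.
\end{proof}

\subsection{General manifolds}

\begin{proof}[\bf Proof of Theorem~\ref{local}]
The cycles $u_N$ are non-zero in $H_*(\HH_\partial(V))$. Otherwise we could apply Lemma~\ref{transfer} to a
compact set containing a null-homology of $u_N$, and conclude that $\scan(\iota_*u_N)=0$. Hence $\K$ is large in
$\HH_\partial(V)$. It is also large in $\HH_\partial(V^+)$, because the inclusion of these groups is a homotopy
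equivalence.

Let $\mathcal N$ be an open neighborhood of $\id_M$ in $G$. Place $V^+$ in a coordinate ball so small that
$\HH_\partial(V^+)\subset\mathcal N$. Choose compact collars $C_1\subset\operatorname{int}C_2$ of $\partial V^+$ which
miss $V$. We use the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}. It shows that every
embedding $f:C_2\to M$ near the inclusion agrees on $C_1$ with a homeomorphism $\phi(f)$ supported in $C_2$, where
$\phi$ is continuous and sends the inclusion to $\id_M$.

Let $\mathcal O$ be the open set of $h\in\mathcal N$ for which $\phi(h|_{C_2})$ is defined. It contains
$\HH_\partial(V)$. The formula
$$h\longmapsto\big(\phi(h|_{C_2})^{-1}h\big)\big|_{V^+}$$
defines a continuous map $\mathcal O\to\HH_\partial(V^+)$ which is the inclusion on $\HH_\partial(V)$. So $\K$ is
large in $\mathcal O$. The remaining assertions follow from Lemma~\ref{nolarge}, since $l_2$ and
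$l_2\times\IR^\infty$ are locally convex.
\end{proof}

\end{document}
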